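\documentclass[11pt]{article}
\usepackage{amssymb, latexsym, amsmath, amsthm}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\H{\mathcal H}
\def\E{\mathcal E}
\newcommand{\prfe}{\hspace*{\fill} $\Box$

\smallskip \noindent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\sloppy

\title{Black hole formation beyond the turning point for steady state
families of the Einstein-Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the standard one-parameter families of static polytropic shells
of the spherically symmetric Einstein-Vlasov system, with a large lower
cut-off for the angular momentum. Along such a family the mass passes
through a maximum. We prove that before this turning point no small
perturbation collapses, while beyond it arbitrarily small perturbations
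collapse to a black hole which contains almost all the mass. Shortly
beyond the turning point, perturbations of the opposite sign launch
global solutions without trapped surfaces, so these steady states lie
exactly on the threshold of black hole formation. The results exclude an
interval about the turning point which shrinks to a point as the cut-off
grows.
\end{abstract}

\section{Introduction}

The subject of this paper is the spherically symmetric, asymptotically
flat Einstein-Vlasov system. In order to follow the matter across a
horizon we write the metric in ingoing Eddington-Finkelstein form,
\[
ds^2=-ab^2dt^2+2b\,dt\,dr+r^2d\Omega^2,\qquad a=1-\frac{2m}{r}.
\]
The system then reads
\be\label{vlasov}
\partial_tf+\partial_ph\,\partial_rf-\partial_rh\,\partial_pf=0,\qquad
h=\frac b2\left(ap+\frac{1+L/r^2}{p}\right),
\ee
\be\label{field}
\partial_rm=\frac1b\iint hf\,dp\,dL,\qquad
\partial_rb=\frac br\iint pf\,dp\,dL,
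\ee
with $m(t,0)=0$ and $b(t,\infty)=1$. Here $t$ is advanced time, $p>0$ is
the momentum conjugate to $r$, $L$ is the square of the angular momentum,
and $h$ is the particle energy. The rest mass of the particles, the speed
of light, and the gravitational constant equal $1$. The function
$f=f(t,r,p,L)\geq0$ is $4\pi^2$ times the usual phase space density, so
that $f\,dr\,dp\,dL$ counts particles. The other Einstein equations follow
from these, cf.~\cite{AR3}. The total mass $M=m(t,\infty)$, the particle
number $N$, and all Casimir functionals $\iiint\Phi(f,L)\,dr\,dp\,dL$ are
conserved. A sphere of symmetry is trapped iff $2m>r$.

Steady states are obtained by prescribing $f$ as a function of $h$ and
$L$. A standard choice \cite{Rein99,AR1,AR2} is the polytropic shell
\be\label{ansatz}
f=\left(1-h/\bar E\right)_+^k\,(L-L_0)_+^l .
\ee
For fixed $k$, $l$, and $L_0>0$ it yields a family with the parameter
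$\kappa=\ln(\bar E/b(0))>0$, the cut-off energy $\bar E$ being part of the
solution. The mass-radius curves of such families typically spiral
\cite{AR2}. {\sc Ramming} and {\sc Rein} \cite{RaRe} proved that spirals
also occur for the Vlasov-Poisson system, and they singled out as an open
problem the turning point principle for Vlasov type equations: what
happens dynamically when a steady state passes the first maximum of the
mass? For the Newtonian King models stability is not affected. For
relativistic clusters the expected answer goes back to {\sc Zel'dovich}
and {\sc Podurets} \cite{ZP}: stability is lost at a turning point, and
the cluster collapses to a black hole.

Numerically, this collapse is well documented \cite{ST,AR1}. An unstable
steady state collapses when it is perturbed in one direction, and it
expands or oscillates when it is perturbed in the other. Unstable steadystates are therefore believed to be the critical solutions of so-called
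type~I critical collapse \cite{RRS,OC,AR1}, where the black hole mass
jumps from zero to a positive value at the threshold.

Let us recall what has been proved. Steady states of small central
redshift are linearly stable \cite{HR}. {\sc Had\v zi\'c, Lin}, and
{\sc Rein} \cite{HLR} showed that isotropic steady states of large
central redshift have a growing mode, and they formulated the expectation
that the perturbations of such a state split into collapsing and global
ones. A linear turning point principle holds for relativistic fluids
\cite{HL}. For collisionless matter it cannot be expected for every
family \cite{GSR}; see the review \cite{Rein23}. Black holes are known to
form from certain classes of strongly ingoing data \cite{AKR,AR3}, but
these are far from any equilibrium. {\sc Kehle} and {\sc Unger} \cite{KU}
constructed threshold solutions for charged Vlasov matter; these are
extremal black holes. To our knowledge it has not been shown for any
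regular steady state of the Einstein-Vlasov system that arbitrarily small
perturbations of it form a black hole. Instability alone does not give
this, since it says nothing about a solution once it has left a small
neighborhood of the steady state.

We prove the whole scenario for the families \eqref{ansatz} with $L_0$
large. These steady states are geometrically thin, but strongly
self-gravitating. Thin static Vlasov shells were studied in
\cite{A07,GlRa}, and the motion of an infinitely thin shell is governed by
an ordinary differential equation due to {\sc Israel} and {\sc Evans}
\cite{Is,Ev}. We show that two explicit functionals of $f$ obey this
equation, up to an error which is controlled by conservation of mass.
This describes the collapse once it is under way. It cannot describe its
beginning, because the perturbation may be arbitrarily small compared to
the thickness of the shell, and hence compared to the error. For that
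stage we prove that the steady state minimizes an energy-Casimir
functional, penalized by the square of a virial. This is a local version
of the potential well method of {\sc Payne} and {\sc Sattinger} \cite{PS}
and {\sc Berestycki} and {\sc Cazenave} \cite{BC}, combined with
energy-Casimir minimization as in \cite{GR}. Individual particles are
controlled for unlimited time by an argument in the spirit of
{\sc Batt} \cite{Ba}.

The main result is stated in the next section. In Section~3 we introduce
the two collective variables and deduce the result from three
propositions, which are proved in Section~4. The static problem is
treated in the appendix.

\section{The main result}

We fix $k,l>1$ and let $n:=k+l+3/2$. If lengths are measured in units of
$\sqrt{L_0}$, the ansatz \eqref{ansatz} becomes
\be\label{ansatzeps}
f=\epsilon^{-n-1}\left(1-h/\bar E\right)_+^k(L-1)_+^l,\qquad
\epsilon:=L_0^{-(l+1)/(n+1)}.
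\ee
We denote the steady state with parameter $\kappa$ by
$f_{\kappa,\epsilon}$. From here on a subscript $0$ refers to the limit
$\epsilon\to0$. For $\kappa>0$ let
\be\label{limit}
\begin{array}{c}
\displaystyle \beta^2:=1-e^{-2\kappa},\quad
x:=\frac{2\beta^2}{1+2\beta^2},\quad R_0:=(e^{2\kappa}-1)^{-1/2},\quad
B_0:=1-x,\medskip\\
N_0:=xR_0e^{-\kappa},\quad M_0:=R_0x(1-x/2),\quad
E_0:=B_0e^\kappa,\quad q_0:=e^\kappa/B_0 .
\end{array}
\ee

\begin{lemma}\label{static}
Let $\kappa$ vary in a compact subinterval of $]0,\ln2[$, and let
$\epsilon>0$ be small. Then $f_{\kappa,\epsilon}\in C^1$ is supported in a
single shell $R_0\leq r\leq R_0+O(\epsilon)$. Its outer radius, mass,
particle number, and cut-off energy extend to $C^2$ functions of
$(\kappa,\epsilon)$ up to $\epsilon=0$, where they equal $R_0$, $M_0$,
$N_0$, and $E_0$. As $\epsilon\to0$, $b(0)\to B_0$, and
$(r,p/b,L)\to(R_0,q_0,1)$ uniformly on the support.
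\end{lemma}

The proof is given in the appendix. By \eqref{limit},
\[
N_0^2=\frac{x(2-3x)^2}{2(1-x)},\qquad
\frac{dM_0}{d\kappa}=E_0\frac{dN_0}{d\kappa},
\]
and $dN_0/d\kappa$ has the sign of $6x^2-9x+2$. Hence $M_0$ and $N_0$
have exactly one critical point, a non-degenerate maximum, at
\[
\kappa_*:=\frac12\ln\frac{9+\sqrt{33}}{12}\approx0.103 .
\]
For small $\epsilon$ the mass of $f_{\kappa,\epsilon}$ thus has exactly
one turning point in the range considered, and this point tends to
$\kappa_*$. As $\kappa$ increases from $\kappa_*$ to $\ln2$, the ratio
$2M_0/R_0$ increases from about $0.47$ to $0.84$.

\begin{theorem}\label{main}
There exists $\kappa_1>\kappa_*$ with the following property. Let
$I\subset\,]0,\ln2[\,\setminus\{\kappa_*\}$ be compact, and let
$0<\vartheta<1$. Then for all sufficiently small $\epsilon>0$ and all
$\kappa\in I$ the following holds.
\begin{itemize}
\item[(a)] Let $\kappa<\kappa_*$. All $C^1$ data which are sufficiently
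close to $f_{\kappa,\epsilon}$ in $L^\infty$, and which are supported
sufficiently close to its support, launch global solutions with
$\sup_{t\geq0,r>0}2m/r<1$.
\item[(b)] Let $\kappa>\kappa_*$. There is a curve of compactly supported
data $f^\sigma$, $|\sigma|<\sigma_0$, which have the same particle number
and Casimir functionals as $f_{\kappa,\epsilon}$ and converge to
$f_{\kappa,\epsilon}$ in $C^1$ as $\sigma\to0$, such that for {\em every}
$\sigma\in\,]-\sigma_0,0[$ the solution launched by $f^\sigma$ collapses:
at some finite time it is still regular, and all spheres with
\[
\vartheta M\leq r\leq(2-\vartheta)M
\]
are trapped.
\item[(c)] Let $\kappa_*<\kappa\leq\kappa_1$. For every
$\sigma\in\,]0,\sigma_0[$ the solution launched by $f^\sigma$ is global,
with $\sup_{t\geq0,r>0}2m/r<1$.
\end{itemize}
\end{theorem}

We add some remarks. The state $f^\sigma$ arises from the steady state by
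a radial displacement of size about $\sigma$, cf.~\eqref{deform}. The
convergence holds in $C^j$ for all $j<\min\{k,l\}$. The formation of a
trapped sphere is an open condition, so in case (b) the steady state lies
in the closure of an open set of collapsing data.

As in \cite{AR3} the data are posed on a light cone, but this is
immaterial. For small $\sigma$ the solution stays close to the steady
state up to any fixed time. A static slice of the latter, continued
through the exterior Schwarzschild region, is then spacelike and carries
asymptotically flat Cauchy data close to those of the steady state. By
\cite{Da,DR}, if the development of smooth, compactly supported,
spherically symmetric Einstein-Vlasov data of this kind contains a
trapped sphere, then it contains a black hole and has a complete future
null infinity. In cases (a) and (c) every outgoing radial light ray
escapes, since $dr/dt=ab/2$ is bounded away from zero. So for
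$\kappa_*<\kappa\leq\kappa_1$ the steady state is precisely the threshold
of the family $f^\sigma$, and the size of the black hole does not tend to
zero at the threshold. This is type~I critical behavior.

The theorem does not cover isotropic steady states, and it locates the
onset of collapse only up to an error which vanishes with $\epsilon$.
Part (a) asserts the absence of collapse; orbital stability is not
addressed here.

\section{Radius and central lapse as collective variables}

By a {\em state} we mean an integrable function $f\geq0$, $f\neq0$, with
compact support in $\{r>0,\ p>0,\ 1\leq L\leq2\}$. It is called
{\em $\Lambda$-bounded} if $r\geq1/\Lambda$ and $1/\Lambda\leq p\leq\Lambda$
on its support. No upper bound on $r$ is required. We write
$d\nu=f\,dr\,dp\,dL$. The symbols $\int_<$ and $\int_>$ denote integration
over the particles inside or outside a given radius $r$, the integrand
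being evaluated at the point of integration. Let
\[
\gamma_L^2:=1+\frac L{r^2},\quad\gamma:=\gamma_1,\quad
\omega:=\frac r{\gamma^2},\quad q:=\frac pb,\quad u:=\frac{\gamma_L^2}q,
\quad s(r):=\int_0^rb\,dr',
\]
\[
B:=b(0),\qquad Z:=\frac12\int_0^\infty(1-b)\,dr,\qquad
W:=\frac12\int u\,d\nu .
\]

\begin{lemma}\label{identities}
For every state, $M=Z+W$, $\delta M/\delta f=h$, and
\be\label{constraints}
\frac1b=1+\int_>\frac qr\,d\nu,\quad
bm=\frac12\int_<(b^2q+u)\,d\nu,\quad
rab=s-\int_<u\,d\nu .
\ee
Along the characteristics of a $C^1$ solution,
\be\label{char}
\dot r=\frac{ab^2q-u}{2bq},\qquad
\dot q=-\Gamma q+\frac L{br^3q},\qquad
\dot u=\Gamma u-\frac{Lab}{r^3q},
\ee
where
\be\label{Gamma}
\Gamma:=\frac{bm}{r^2}+\int_>\left(b^2q-\frac{1+3L/r^2}q\right)
\frac{d\nu}{2r^2}
=\int_r^\infty\frac{2bm}{r'^3}dr'-\int_>\frac{1+2L/r^2}{r^2q}\,d\nu .
\ee
Moreover,
\be\label{BZdot}
\dot B=B\,\Gamma(0),\qquad
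\dot Z=\frac12\int\left(\frac{Lab}{r^3q}-\Gamma u\right)d\nu .
\ee
Every $C^1$ state launches a unique local solution, which can be
continued as long as it remains $\Lambda$-bounded for some $\Lambda$.
\end{lemma}
{\bf Proof.}
By \eqref{field}, $db$ is the radial marginal of $b^2qr^{-1}d\nu$, and
$d(bm)$ is that of $\frac12(b^2q+u)\,d\nu$. Together with $rab=rb-2bm$
this gives \eqref{constraints}, and $r\to\infty$ gives $M=Z+W$. To find
$\delta M/\delta f$ we differentiate
$M=\frac12\int b\,(p+\gamma_L^2/p)\,d\nu$, where
$b=\exp(-\int_>p/r\,d\nu)$.

Let $\Xi:=r^{-1}\iint p'(\dot r-\dot r')f(t,r,p',L')\,dp'dL'$, where
$\dot r'$ is the velocity at $(r,p',L')$. From \eqref{vlasov} and
\eqref{field} we obtain along a characteristic
\[
\frac{\dot p}p=-\frac{bm}{r^2}+\frac{bL}{r^3p^2}+\Xi,\qquad
\frac d{dt}\ln b=\Xi-\int_>\frac d{dt}\Bigl(\frac pr\Bigr)\,d\nu .
\]
By antisymmetry $\iint p\,\Xi f\,dp\,dL=0$ for each $r$, so $\Xi$ does not
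contribute to the last integral. This integral therefore equals the
negative of the first integral in \eqref{Gamma}. The equations for
$\dot q$ and $\dot B$ follow, and they imply those for $\dot u$ and
$\dot Z=-\dot W$. The two forms of $\Gamma$ agree by an integration by
parts.

Local existence, uniqueness, and continuous dependence follow by the usual
iteration along characteristics, cf.~\cite{AR3}. In the variables
$(r,q,L)$ the function $f$ is transported by the vector field in
\eqref{char}. The Lipschitz constant of this field is bounded in terms of
$\Lambda$, $N$, and $\|f\|_\infty$, which proves the continuation
criterion.
\prfe

We use \eqref{BZdot} as the definition of $\dot B$ and $\dot Z$ for an
arbitrary state. The radius of a state and its deviation from an
infinitely thin shell are defined by
\[
R:=\frac{2Z}{1-B},\qquad
D:=\int\Bigl(\min\{|r-R|,1\}+(q-\bar q)^2+L-1\Bigr)d\nu,
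\]
where $\bar q:=R(1/B-1)/N$. Note that $R$ is the mean of $r$ with respect
to the probability measure $db/(1-B)$. An infinitely thin shell has the
mass
\[
\H(R,B):=\frac12R(1-B)+\frac{N^2B}{2\omega(R)(1-B)},
\]
and in our variables the Israel-Evans equation is the Hamiltonian system
\be\label{shell}
\dot R=-\frac BR\,\partial_B\H,\qquad\dot B=\frac BR\,\partial_R\H,
\qquad R>0,\ 0<B<1 .
\ee
We collect some elementary facts about it. The function $\H$ is strictly
convex in $B$ and tends to $\infty$ as $B\to1$. Let $X(R):=N\gamma(R)/R$
and $V(R):=\inf_B\H(R,B)$. If $X\geq1$, then $\partial_B\H>0$ and $V=R/2$.
If $X<1$, then the infimum is attained at $B=1-X$, and
\[
V=R\left(X-\frac{X^2}2\right),\qquad
V'=X(1-X)\left(\frac X{2(1-X)}-\frac1{1+R^2}\right).
\]
So $V'(R_0(\kappa))$ has the sign of $N-N_0(\kappa)$. For $N=N_0(\kappa)$
the point $(R_0,B_0)$ is an equilibrium of \eqref{shell} with $\H=M_0$,
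and $V''(R_0)$ has the sign of $dN_0/d\kappa$. There are three cases.
\begin{itemize}
\item If $\kappa<\kappa_*$, then $(R_0,B_0)$ is a non-degenerate minimum of
$\H$.
\item If $\kappa=\kappa_*$, then $V$ is strictly increasing.
\item If $\kappa>\kappa_*$, then $(R_0,B_0)$ is a hyperbolic saddle, and
$V<M_0$ on $]0,R_0[$. For each $R<R_0$ there is exactly one $B$ with
$\H=M_0$ and $\partial_B\H>0$. These points form the {\em inward unstable
separatrix}, along which $R$ reaches every value in $]0,R_0[$ in finite
time.
\end{itemize}
The restriction $\kappa<\ln2$ enters only through the inequality
\be\label{secant}
E_0^2\,\sup_{r>R_0}\frac{\omega(r)-\omega(R_0)}{r-R_0}<1 .
\ee
To verify it we note that $\omega'(R_0)=B_0/E_0^2$, that $\omega$ is
concave for $r^2\geq3$, and that $\omega'\leq9/8$. This settles the case
$x\leq1/3$, where $R_0^2\geq3$. For $1/3\leq x\leq3/5$ we have
$E_0^2=2(1-x)^3/(2-3x)\leq16/25$.

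From now on $\kappa_0\in\,]0,\ln2[$ is a reference value, the quantities
\eqref{limit} are evaluated at $\kappa_0$, and
\[
d(f):=|R-R_0|+|B-B_0|+|N-N_0|+D .
\]
The first proposition reduces the dynamics to \eqref{shell}.

\begin{proposition}\label{reduction}
Let $\E:=M-\H(R,B)$. For $\Lambda$-bounded states with $(R,B,N)$ in a
compact subset of $]0,\infty[\times]0,1[\times]0,\infty[$ the following
holds with uniform constants.
\begin{itemize}
\item[(a)] $|\E|\leq CD$, and $(\dot R,\dot B)$ is given by \eqref{shell}
up to an error $O(D)$.
\item[(b)] There is $\eta>0$ such that $\E\geq cD-C\nu(\{|r-R|>\eta\})$.
\item[(c)] There is $\delta>0$ such that $\E\geq cD$ if $d(f)\leq\delta$.
\end{itemize}
\end{proposition}

The second one controls the support, for unlimited time near a static
shell and for finite time near a moving one.

\begin{proposition}\label{support}
\begin{itemize}
\item[(a)] There exist $\Lambda,\delta>0$ and a neighborhood $U$ of
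$(R_0,q_0,1)$ with the following property. If $(r,q,L)\in U$ on the support
of $f(0)$, and if $d(f(t))\leq\delta$ for $0\leq t<T\leq\infty$, then for
these times $f(t)$ is $\Lambda$-bounded and $ab^2\geq B_0^2/2$.
\item[(b)] Let $(\bar R,\bar B)$ solve \eqref{shell} with $N=N_0$ on
$[0,T]$, $T<\infty$, and let $\Lambda$ be given. There exist $\Lambda'$
and $C$ such that for small $\delta>0$ the following holds. If $f(0)$ is
$\Lambda$-bounded and
\[
|R-\bar R|+|B-\bar B|+|N-N_0|+D\leq\delta\quad\mbox{at}\ t=0,
\]
then the solution exists on $[0,T]$, it is $\Lambda'$-bounded there, and
the left hand side remains below $C\delta$.
\end{itemize}
\end{proposition}

For the third proposition let $\kappa_0>\kappa_*$ and
$V'':=V''(R_0)<0$, evaluated for $N=N_0$. We define the virial $P$ and its
rate of change $F$ by
\[
P:=\alpha_1Z-\alpha_2\ln B,\quad F:=\alpha_1\dot Z-\alpha_2\frac{\dot B}B,
\quad\alpha_1:=\frac{2(1+\beta^2)}{B_0},\quad\alpha_2:=-R_0\beta^2 .
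\]
Then $\delta P/\delta f=\xi(r)\,p$ with $\xi:=(\alpha_1s/2+\alpha_2)/r$.
For a state $f$, with its own $\xi$, and small $\sigma$ we define
$f^\sigma$ by
\be\label{deform}
f^\sigma\left(r+\sigma\xi(r),\frac p{1+\sigma\xi'(r)},L\right):=f(r,p,L).
\ee
This transformation preserves $dr\,dp$ and $L$, and hence $N$ and all
Casimir functionals. The constants $\alpha_1,\alpha_2$ are chosen such
that at $(R_0,B_0)$ the Hamiltonian vector field of $P(R,B)$ is
\[
\frac BR(-\partial_BP,\partial_RP)
=\left(1,\frac{(1+\beta^2)x}{R_0}\right)=:\mathbf e,
\]
the tangent to the curve $B=1-X(R)$. Since $\partial_B\H=0$ on this curve,
$D^2\H(\mathbf e,\cdot)=V''dR$ at the saddle. With $y:=(R-R_0,B-B_0)$,
Proposition~\ref{reduction}(a) thus gives
\be\label{Fapprox}
F=|V''|\,(R-R_0)+O\left(|y|^2+|N-N_0|+D\right).
\ee
Finally, let $\bar E$ be the cut-off energy of $f_{\kappa,\epsilon}$, let
$A:=\epsilon^{-n-1}\bar E^{-k}$, and define the conserved functional
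\[
G(f):=M(f)+\frac k{k+1}\iiint\frac{f^{1+1/k}}{\left(A\,(L-1)^l\right)^{1/k}}
\,dr\,dp\,dL .
\]

\begin{proposition}\label{key}
Let $\kappa_*<\kappa_0<\ln2$, and let $\Lambda$ be given. There exists
$\delta>0$ such that the following holds for all $(\kappa,\epsilon)$ close
to $(\kappa_0,0)$.
\begin{itemize}
\item[(a)] Every $\Lambda$-bounded state $f$ with $d(f)\leq\delta$ and
$N(f)=N(f_{\kappa,\epsilon})$ satisfies
\[
G(f)+F(f)^2/|V''|\geq G(f_{\kappa,\epsilon}).
\]
\item[(b)] For small $\sigma\neq0$,
$G(f_{\kappa,\epsilon}^\sigma)<G(f_{\kappa,\epsilon})$ and
$\sigma F(f_{\kappa,\epsilon}^\sigma)>0$.
\end{itemize}
\end{proposition}

The point is that the inequality in (a) contains no error term. We now
derive the theorem from these propositions.

\smallskip\noindent
{\bf Proof of Thm.~\ref{main}.}
Since $I$ is compact it suffices to fix $\kappa_0\in I$ and to consider
$(\kappa,\epsilon)$ close to $(\kappa_0,0)$. We take $\Lambda$ from
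Proposition~\ref{support}(a) and $\delta$ so small that all three
propositions apply. By Lemma~\ref{static} the data under consideration are
supported in $U$ and satisfy $d(f(0))\leq\tau$, where $\tau\to0$ as
$(\kappa,\epsilon)\to(\kappa_0,0)$. In (a) we first rescale lengths
slightly, if necessary, so that $L\geq1$ on the support. Let $\H_0$ denote
$\H$ with $N=N_0$. As long as $d(f(t))\leq\delta$, the solution can be
continued, $2m/r\leq1-B_0^2/2$, and
\be\label{energy}
cD\leq\E=M_0-\H_0(R,B)+O(\tau).
\ee

\smallskip\noindent
{\em Part (a).}
Here $\H_0\geq M_0+c|y|^2$, so $|y|^2+D\leq C\tau$ by \eqref{energy}. Hence
$d(f(t))$ never reaches $\delta$.

\smallskip\noindent
{\em Part (b).}
We take $f(0)=f_{\kappa,\epsilon}^\sigma$ with $\sigma<0$ small. Let
$(y_u,y_s)$ be linear coordinates along the eigenvectors of \eqref{shell}
at the saddle, with eigenvalues $\pm\lambda$, and let
$|y|=\max\{|y_u|,|y_s|\}$. The unstable eigenvector is a null vector of
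$D^2\H_0$, so its $R$-component is not zero, and we take it to be
positive. By \eqref{energy}, $D\leq C(\tau+|y|^2)$. Therefore
\be\label{hyp}
\dot y_u=\lambda y_u+O(\tau+|y|^2),\qquad
\dot y_s=-\lambda y_s+O(\tau+|y|^2),
\ee
and we can fix a small $\rho>0$, independent of $\tau$ and $\sigma$, such
that $d(f(t))<\delta$ as long as $|y|\leq\rho$. During this time
Proposition~\ref{key} and the conservation of $G$ imply that
\be\label{virial}
\dot P=F\leq-\left(|V''|\bigl(G(f_{\kappa,\epsilon})-G(f(0))\bigr)
\right)^{1/2}<0,
\ee
because $F$ is continuous in $t$ and initially negative. But $P$ is
bounded for $|y|\leq\rho$. Hence there are first times $t_1<t_2<\infty$ at
which $|y|=\sqrt\tau$ and $|y|=\rho$ respectively. We have no bound on
$t_1$ which is uniform in $\sigma$, and none is needed.

By \eqref{hyp}, $y_s=O(\tau)$ on $[0,t_1]$, so $|y_u(t_1)|=\sqrt\tau$ and
\[
P(t_1)-P(0)=c_uy_u(t_1)+O(\tau).
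\]
Here $c_u>0$, since by \eqref{Fapprox} $\lambda c_u$ equals $|V''|$ times
the $R$-component of the unstable eigenvector. Thus \eqref{virial} forces
$y_u(t_1)=-\sqrt\tau$.

On $[t_1,t_2]$ the cone $|y_s|\leq-y_u$ is invariant under \eqref{hyp}, and
$-y_u$ grows at least at the exponential rate $\lambda/2$. So
$\int_{t_1}^{t_2}|y|\,dt\leq C\rho$. Since \eqref{shell} conserves $\H$,
Proposition~\ref{reduction} gives
\[
|\dot\E|\leq C|\nabla\H|\,D\leq C|y|\,\E\quad\mbox{on}\ [t_1,t_2],
\]
and hence $\E(t_2)\leq C\E(t_1)\leq C\tau$. At time $t_2$ we therefore have
\[
D=O(\tau),\quad\H_0=M_0+O(\tau),\quad y_u=-\rho,\quad|y_s|\leq\rho .
\]
As $\tau\to0$, the point $(R,B)(t_2)$ converges, uniformly in $\sigma$, to
the point with $y_u=-\rho$ on the inward unstable separatrix. We follow
the separatrix from there until $\bar R=\vartheta M_0/2$, which takes a
fixed time $T$, and apply Proposition~\ref{support}(b). At time $t_2+T$
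the number of particles with $r\geq\vartheta M$ tends to $0$ with $\tau$.
By \eqref{constraints}, $b=1-o(1)$ and $m=M-o(1)$ for $r\geq\vartheta M$,
which proves (b).

\smallskip\noindent
{\em Part (c).}
This time we use Propositions~\ref{reduction}(c) and \ref{support}(a) with
the reference value $\kappa_*$. We mark the corresponding objects by a
star, and we take the corresponding $\Lambda$ in Proposition~\ref{key}. Fix
a small $\rho_*>0$. For $N=N_*$ we have $V(R_*+\rho_*)>M_*$. We choose
$\kappa_1$ so close to $\kappa_*$ that for $\kappa_*<\kappa_0\leq\kappa_1$
\[
(R_0,q_0,1)\in U_*,\qquad
|R_0-R_*|+|B_0-B_*|+|N_0-N_*|+|M_0-M_*|\leq\rho_*^2,
\]
and that $V(R_*+\rho_*)>M_0$ for $N=N_0$. As long as
$d_*(f(t))\leq\delta_*$,
\be\label{valley}
V(R)+c\,(B-1+X(R))^2+cD\leq M=M_0+O(\tau).
\ee
If $|R-R_*|\leq\rho_*$, this implies $d_*(f(t))\leq C\rho_*<\delta_*$, and
it also shows that $R$ cannot reach $R_*+\rho_*$.

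It remains to bound $R$ from below. Fix a small $\rho<\rho_*/2$, depending
on $\kappa_0$. In the strip $|R-R_0|\leq\rho$, \eqref{valley} gives
$|y|\leq C\rho$ and $D\leq C\rho^2$. So Proposition~\ref{key} applies
there, and $F\neq0$ whenever the solution launched by
$f^\sigma_{\kappa,\epsilon}$ is in the strip. For $\sigma>0$ it starts in
the strip with $F>0$. By \eqref{Fapprox}, $F>0$ whenever it re-enters at
$R=R_0+\rho$, whereas $F<0$ at $R=R_0-\rho$. Hence the latter value is
never reached, and $d_*(f(t))<\delta_*$ for all $t\geq0$.
\prfe

\section{Proof of Propositions~\ref{reduction}, \ref{support},
and \ref{key}}

\subsection{The reduction to two variables}

{\bf Proof of Prop.~\ref{reduction}.}
{\em Step~1.} Let $e:=\gamma(R)^2/\bar q$. We insert
\[
\frac{\gamma^2}{2q}=e-\frac{e^2q}{2\gamma^2}
+\frac{(\gamma^2-eq)^2}{2\gamma^2q}
\]
into $M=Z+W$. By \eqref{constraints},
$\int q\gamma^{-2}d\nu=\int\omega'(1/b-1)\,dr$. This yields the identity
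\be\label{Eid}
\E=\frac{e^2}2\left(\frac1B-1\right)\Delta
+\int\left(\frac{(\gamma^2-eq)^2}{2\gamma^2q}+\frac{L-1}{2r^2q}\right)d\nu,
\ee
where
\[
\Delta:=\omega(R)-\int_0^\infty\omega'\,\frac{1/b-1}{1/B-1}\,dr .
\]
The function $\theta:=(1-b)/(1-B)$ decreases from $1$ to $0$, and
$\int\theta\,dr=R$. Hence
\be\label{Delta}
\Delta=\int_0^\infty\left[\omega'\,\frac{1-B}b\,\theta(1-\theta)
-\bigl(\omega'-\omega'(R)\bigr)\bigl(\theta-1_{r<R}\bigr)\right]dr .
\ee
Let $\chi:=|\theta-1_{r<R}|$. Then
\[
\int\chi\,dr=\int\frac{|r-R|\,b^2q}{r\,(1-B)}\,d\nu
\]
is comparable to $\int\min\{|r-R|,1\}\,d\nu$. If $r,r'$ are independent
with the law $-d\theta$, then $\int\theta(1-\theta)\,dr$ is half the mean
of $|r-r'|$, while $\int\chi\,dr$ is the mean of $|r-R|$. By Jensen's
inequality,
\be\label{jensen}
\frac12\int\chi\,dr\leq\int\theta(1-\theta)\,dr\leq\int\chi\,dr .
\ee
Now $|\E|\leq CD$ is clear. Moreover, the integrand in \eqref{Eid} is
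non-negative, and it dominates $c\,((q-\bar q)^2+L-1)$ up to a multiple of
$\min\{|r-R|,1\}$. It therefore suffices to prove (b) and (c) with $\Delta$
in place of $\E$ and $\int\chi\,dr$ in place of $D$.

\smallskip\noindent
{\em Step~2.} The first term in \eqref{Delta} is at least
$c\,\theta(1-\theta)$. The second one is bounded by $C\eta\chi$ for
$|r-R|\leq\eta$, and by $C\chi$ elsewhere. Since
$\int_{|r-R|>\eta}\chi\,dr\leq C\nu(\{|r-R|>\eta\})$, part (b) follows from
\eqref{jensen} if $\eta$ is small.

For (c) we look more closely at the region $|r-R|>\eta$, where
$\chi\leq CD/\eta$. There the integrand in \eqref{Delta} equals
\[
\chi\,\bigl[\omega'/B-\omega'(R)+O(\chi)\bigr]\ \ \mbox{if}\ r<R,\qquad
\chi\,\bigl[\omega'(R)-B\omega'+O(\chi)\bigr]\ \ \mbox{if}\ r>R .
\]
Consider first $(R,B)=(R_0,B_0)$, and omit the $O(\chi)$ terms. Since
$\omega(r)/r$ has a positive derivative, the mean of $\omega'$ over
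$[r,R_0]$ exceeds $\omega(R_0)/R_0=B_0\,\omega'(R_0)$, uniformly in
$1/\Lambda\leq r<R_0$. So the mean of the first bracket over $[r,R_0]$ is at
least some $c>0$. By \eqref{secant} the same is true for the second
bracket and all intervals $[R_0,r]$. These bounds persist for the
intervals $[r,R-\eta]$ and $[R+\eta,r]$, with $c$ independent of $\eta$, if
$\eta$ and $\delta$ are small. On either side $\chi$ is monotone, and hence
a superposition of indicator functions of such intervals. If
$\delta\ll\eta$, the region $|r-R|>\eta$ thus contributes at least
$c\int_{|r-R|>\eta}\chi\,dr$. Altogether,
\[
\Delta\geq c\int\theta(1-\theta)\,dr-C\eta\int\chi\,dr,
\]
and (c) follows.

\smallskip\noindent
{\em Step~3.} In this step $\gamma=\gamma(R)$. In terms of $B$, $Z$, and
$W=\H-Z$ the system \eqref{shell} reads
\be\label{shell2}
\frac{\dot B}B=\frac{1-B}{2R}-\frac{(1+3/R^2)\,W}{\gamma^2R^2},\qquad
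\dot Z=W\left(\frac B{\gamma^2R^3}-\frac Z{R^2}\right).
\ee
For a state, $W=\H-Z+O(D)$ by Step~1, so it suffices to show that
\eqref{BZdot} agrees with \eqref{shell2} up to $O(D)$. For $\dot B$ this
follows from the first form of $\Gamma(0)$ if we replace $r$ by $R$ and $L$
by $1$ in the coefficients of the measures $db$ and $u\,d\nu$. For $\dot Z$
let $w(r):=\frac12\int_<u\,d\nu$. By \eqref{constraints} and the second
form of $\Gamma$,
\[
ab=B-\frac{2w}R,\qquad
\Gamma=\frac M{R^2}-\frac{2(1+2/R^2)}{\gamma^2R^2}\,(W-w),
\]
up to errors $O(D+\min\{|r-R|,1\})$. Since $\int w\,dw=W^2/2$,
\[
\dot Z=\int\left(\frac{ab}{\gamma^2R^3}-\Gamma\right)dw+O(D)
=W\left(\frac B{\gamma^2R^3}+\frac{W-M}{R^2}\right)+O(D),
\]
and $W-M=-Z$.
\prfe

\subsection{Control of the support}

The metric of the static, infinitely thin shell is described by
\[
(A_0,b_0,\Gamma_0):=\left\{\begin{array}{ll}
(B_0^2,\ B_0,\ 0),&r<R_0,\smallskip\\
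(1-2M_0/r,\ 1,\ M_0/r^2),&r>R_0 .\end{array}\right.
\]
The function $A_0$ is Lipschitz continuous, and $A_0\geq B_0^2$.

\begin{lemma}\label{coeff}
For $\Lambda$-bounded states with $d(f)\to0$ we have $ab^2\to A_0$
uniformly in $r$. For every $\eta>0$, $b\to b_0$ and
$r^2(\Gamma-\Gamma_0)\to0$ uniformly in $r\geq1/\Lambda$,
$|r-R_0|\geq\eta$.
\end{lemma}
{\bf Proof.}
Away from $R_0$ the claims follow from \eqref{constraints} and the first
form of $\Gamma$. Note that $\Gamma(0)=\dot B/B\to0$ by
Proposition~\ref{reduction}(a), because $(R_0,B_0)$ is an equilibrium. For
$|r-R_0|\leq\eta$ let $\zeta(r):=1-(x/N_0)\int_<d\nu\in[B_0-o(1),1]$. Then
\eqref{constraints} and \eqref{limit} give $1/b=\zeta/B_0+o(1)$ and
$ab=B_0\zeta+O(\eta)+o(1)$. So $ab^2=B_0^2+O(\eta)+o(1)$.
\prfe

The particle energy in this metric is
\[
h_0(r,q,L):=\frac12\left(A_0(r)\,q+\gamma_L^2/q\right)\geq\sqrt{A_0}\,\gamma_L .
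\]
For $r>R_0$ we have
$\omega\,(A_0\gamma^2-E_0^2)=r-R_0-E_0^2(\omega-\omega(R_0))$. By
\eqref{secant}, $h_0$ attains its minimum $E_0<1$ only at $(R_0,q_0,1)$,
and it is bounded away from $E_0$ outside any neighborhood of this point.

\smallskip\noindent
{\bf Proof of Prop.~\ref{support}.}
{\em Part (a).}
Let $h_1^2:=2\sup\{A_0\gamma_L^2\mid r\geq R_0/2,\ L\leq2\}$ and
$U:=\{h_0<h_1\}$. We choose $\Lambda$ such that a state with $B\geq B_0/2$
is $\Lambda$-bounded if $h_0\leq h_1+2$ on its support. By continuity it
suffices to show that, for small $\delta$, this bound on $h_0$ improves to
$h_0\leq h_1+1$. Constants may depend on $\Lambda$, and $o(1)$ refers to
$\delta\to0$.

Consider a characteristic on a time interval on which $h_0\geq h_1$, and
let $\varpi:=\frac12(A_0q-u)$. By \eqref{char} and Lemma~\ref{coeff},
\[
bq\,\dot r=\varpi+o(1),\qquad\varpi^2=h_0^2-A_0\gamma_L^2 .
\]
While $r\geq R_0/2$ we have $\varpi^2\geq h_1^2/2$, so $\dot r$ keeps its
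sign and $|\dot r|\geq c$. While $r\leq R_0/2$,
\[
\dot\varpi=\frac{B_0L}{r^3q}+o(1)\geq c,
\]
and $\varpi$ is bounded. The motion therefore consists of at most one
inward passage, one stay of bounded duration in $r\leq R_0/2$, and one
outward passage. In particular $\int r^{-2}dt\leq C$, and the time spent in
the layer $|r-R_0|\leq\eta$ is at most $C\eta$.

In this layer $|\dot h_0|\leq C$. Outside of it, $\dot h_0$ would vanish if
$(ab^2,b,\Gamma)$ in \eqref{char} were replaced by $(A_0,b_0,\Gamma_0)$, so
$|\dot h_0|\leq o(1)\,r^{-2}$ by Lemma~\ref{coeff}. Over the whole time
interval, however long, $h_0$ changes by at most $C\eta+o(1)$. This is less
than $1$ if we choose first $\eta$ and then $\delta$ small. The bound on
$ab^2$ follows from Lemma~\ref{coeff}.

\smallskip\noindent
{\em Part (b).}
Let $\Lambda'>\Lambda$ be arbitrary for the moment. We argue on the largest
subinterval of $[0,T]$ on which $f$ is $\Lambda'$-bounded and $(R,B)$ stays
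in a fixed compact neighborhood of the given orbit. Take $\eta$ from
Proposition~\ref{reduction}(b), and a smooth $\psi\geq0$ which vanishes on
$[-\eta/2,\eta/2]$ and equals $1$ outside $[-\eta,\eta]$. For a suitable
constant $C$ the quantity
\[
\E+C\int\psi(r-R)\,d\nu
\]
is comparable to $D$. Its time derivative is $O(D)$. For the first term
this holds because \eqref{shell} conserves $\H$, and for the second
because $\dot r$ and $\dot R$ are bounded. By Gronwall's lemma, first $D$
and then $|R-\bar R|+|B-\bar B|$ are bounded by $C(\Lambda')\,\delta$.

Let $r_1:=\frac12\min\bar R$, and let $C_0$ denote constants which depend
only on the given orbit. If $\delta$ is small, depending on $\Lambda'$,
then by \eqref{constraints} and \eqref{Gamma}
\[
|\Gamma|+|ab|+1/b+|\dot B|\leq C_0,
\]
while $b=B+o(1)$ and $ab=B+o(1)$ for $r\leq r_1$. Along a characteristic,
\[
\frac d{dt}\left(B^2q+u\right)=2B\dot Bq-\Gamma\,(B^2q-u)
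+\frac L{r^3q}\left(\frac{B^2}b-ab\right).
\]
The last term is $o(1)$ for $r\leq r_1$, and it is at most $C_0u$ for
$r\geq r_1$. Hence $B^2q+u$ is bounded on $[0,T]$ by a constant which does
not depend on $\Lambda'$. This bounds $q$, $1/q$, and $\gamma_L^2=uq$. We
can therefore fix $\Lambda'$ such that $f$ stays $(\Lambda'/2)$-bounded,
and our subinterval is all of $[0,T]$.
\prfe

\subsection{The deformation}

\begin{lemma}\label{deformlemma}
Let $\kappa_0>\kappa_*$. For every continuous state,
$\frac d{d\sigma}M(f^\sigma)|_{\sigma=0}=-F(f)$. If along a sequence of such
states $N\to N_0$, and $(r,q,L)\to(R_0,q_0,1)$ uniformly on the support,
then
\[
\frac{d^2}{d\sigma^2}M(f^\sigma)\Big|_{\sigma=0}\to V'',\qquad
\frac d{d\sigma}F(f^\sigma)\Big|_{\sigma=0}\to|V''| .
\]
\end{lemma}
{\bf Proof.}
The map in \eqref{deform} preserves the radial order of the particles.
Hence $M(f^\sigma)$ and $F(f^\sigma)$ are iterated integrals with respect
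to the undeformed measure $d\nu$, in which $\sigma$ enters only through
$r+\sigma\xi$ and $p/(1+\sigma\xi')$. They are smooth in $\sigma$. Along
the given sequence their derivatives of each order are uniformly bounded
on a fixed interval, because $\xi$ and $\xi'$ are bounded on the supports.

If $f\in C^1$, then $\delta M/\delta f=h$ and $\delta P/\delta f=\xi p$
imply that
\[
\frac d{d\sigma}M(f^\sigma)\Big|_{\sigma=0}
=\int\left(\xi\,\partial_rh-\xi'p\,\partial_ph\right)d\nu=-F(f).
\]
The general case follows by uniform approximation.

Now we follow one particle under the deformation. Since
$(r\xi)'=\alpha_1b/2$, we find at $\sigma=0$
\[
\frac d{d\sigma}\ln b=\frac{\alpha_1}2\int_r^\infty\frac{db}{r'},\qquad
\frac d{d\sigma}\ln q=\frac\xi r-\frac{\alpha_1b}{2r}
-\frac{\alpha_1}2\int_r^\infty\frac{db}{r'} .
\]
Along the sequence $\xi\to1$ uniformly on the support, and the last
expression converges uniformly to the constant $(1-\alpha_1/2)/R_0$. So to
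first order all particles are displaced and accelerated by the same
amount, and
\[
D(f^\sigma)=O(\sigma^4)+o(1),\qquad
y(f^\sigma)=\sigma\mathbf e+O(\sigma^2)+o(1).
\]
By Proposition~\ref{reduction}(a) and \eqref{Fapprox},
\[
M(f^\sigma)=M_0+\frac12V''\sigma^2+O(\sigma^3)+o(1),\qquad
F(f^\sigma)=|V''|\sigma+O(\sigma^2)+o(1).
\]
Together with the uniform bounds on the derivatives this proves the
lemma.
\prfe

\subsection{Concluding the proof of Prop.~\ref{key}}

Part (b) follows from Lemmas~\ref{static} and \ref{deformlemma}, since
$F(f_{\kappa,\epsilon})=0$ and the Casimir part of $G$ does not depend on
$\sigma$. We prove (a).

We may increase $\Lambda$ such that $R_0>2/\Lambda$ and
$[B_0q_0,q_0]\subset\,]2/\Lambda,\Lambda/2[$. For $r_2\geq2R_0$ let
\[
Q:=[1/\Lambda,r_2]\times[1/\Lambda,\Lambda]\times[1,2].
\]
We minimize $J:=G+F^2/|V''|$ over the set $\mathcal A$ of all states
supported in $Q$ with $N(f)=N(f_{\kappa,\epsilon})$ and $d(f)\leq\delta$.
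All estimates below are uniform in $r_2$, and $o(1)$ refers to
$(\kappa,\epsilon)\to(\kappa_0,0)$. Since $r_2$ is arbitrary, it suffices
to show that $f_{\kappa,\epsilon}$ is a minimizer.

\smallskip\noindent
{\em Step~1: Existence.}
We have $f_{\kappa,\epsilon}\in\mathcal A$. The Casimir part of
$G(f_{\kappa,\epsilon})$ equals $\frac k{k+1}\int(\bar E-h)\,d\nu=o(1)$, so
$J(f_{\kappa,\epsilon})=M_0+o(1)$. A minimizing sequence is bounded in
$L^{1+1/k}(Q)$, and a subsequence converges weakly. Along it the cumulative
integrals $b$, $bm$, and $\Gamma$ converge uniformly. Hence $N$, $M$, $F$,
and $d$ converge, while the Casimir part is lower semicontinuous. So a
minimizer $f$ exists.

Up to cubic terms, $\H_0-M_0+|V''|(R-R_0)^2$ equals
\[
\frac12|V''|\,(R-R_0)^2+\frac12\partial_B^2\H_0\,(B-1+X(R))^2,
\]
which is positive definite in $y$. By Proposition~\ref{reduction}(c) and
\eqref{Fapprox} we can therefore fix $\delta$ such that
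\[
J\geq M_0+c\,(|y|^2+D)-o(1)\quad\mbox{on}\ \mathcal A .
\]
The minimizer thus satisfies $d(f)=o(1)$ and $F(f)=o(1)$. In particular,
the constraint $d(f)\leq\delta$ is not active.

\smallskip\noindent
{\em Step~2: The Euler-Lagrange equation.}
By \eqref{constraints}, \eqref{Gamma}, and \eqref{BZdot}, $F$ is built from
integrals $\int_<$ and $\int_>$ of bounded, smooth expressions, where we
use $ab=b-2bm/r$ and the first form of $\Gamma$. Hence $F$ is
differentiable in $L^1(Q)$, and $\delta F/\delta f$ is continuous and
uniformly bounded on $Q$. Variations which keep $f\geq0$ and $N$ fixed
show that for some constant $E'$
\be\label{EL}
f=A\,(L-1)^l\left(E'-h-\frac{2F(f)}{|V''|}\frac{\delta F}{\delta f}
\right)_+^k\quad\mbox{on}\ Q .
\ee
In particular $f$ is continuous. By Lemma~\ref{coeff} the bracket equals
$E'-h_0+o(1)$, uniformly on $Q$. Since $f\neq0$, $E'\geq E_0-o(1)$. If
$E'\geq E_0+c$, then $N\geq c'A$, which is impossible because
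$A\to\infty$. So $E'=E_0+o(1)$, and $h_0\leq E_0+o(1)$ on the support of
$f$. Consequently $(r,q,L)\to(R_0,q_0,1)$ uniformly on this support, which
therefore stays away from all faces of $Q$ except $L=1$.

\smallskip\noindent
{\em Step~3: The multiplier vanishes.}
By Step~2, $f^\sigma\in\mathcal A$ for small $\sigma$ of either sign.
Lemma~\ref{deformlemma} gives
\[
0=\frac d{d\sigma}J(f^\sigma)\Big|_{\sigma=0}
=-F(f)+\frac{2F(f)}{|V''|}\bigl(|V''|+o(1)\bigr)=F(f)\,(1+o(1)).
\]
Hence $F(f)=0$.

\smallskip\noindent
{\em Step~4: Identification.}
Now \eqref{EL} says that $f=A\,(L-1)^l(E'-h)_+^k$ for $r\leq r_2$, where $h$
is induced by $f$ itself. Indeed, this expression vanishes at the points
with $r\leq r_2$ and $L\geq1$ which lie outside of $Q$, since
$ab^2=A_0+o(1)$ and $E'=E_0+o(1)$. So $f$ solves the static problem of the
appendix, and by Lemma~\ref{static}, $f=f_{\kappa',\epsilon'}$ with
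\[
\kappa'=\ln(E'/B)=\kappa_0+o(1),\qquad\epsilon'^{\,-n-1}=A\,E'^k .
\]
The pairs $(\kappa,\epsilon)$ and $(\kappa',\epsilon')$ have the same image
under the $C^1$ map
\[
(\kappa,\epsilon)\mapsto\left(N(f_{\kappa,\epsilon}),\
\epsilon\,\bar E(\kappa,\epsilon)^{k/(n+1)}\right).
\]
Its Jacobian at $(\kappa_0,0)$ is regular because $dN_0/d\kappa\neq0$, so it
is one-to-one nearby. Thus $f=f_{\kappa,\epsilon}$, which completes the
proof of Proposition~\ref{key} and of Theorem~\ref{main}.
\prfe

\appendix

\section{The static shells}

{\bf Proof of Lemma~\ref{static}.}
For a static solution with $a>0$ let $e^{2\mu}:=ab^2$, and substitute
$p=a^{-1/2}(v+w)$ with $v:=(\gamma_L^2+w^2)^{1/2}$, $w\in\mathbb R$. Then
$h=e^\mu v$, and \eqref{field} takes the usual form
\[
m'=\varrho,\qquad\mu'=\frac{m/r+\Pi}{r-2m},\qquad
N'=\frac{\varrho_1}{\sqrt{1-2m/r}} .
\]
Here $N(r)$ is the number of particles inside $r$, and $\varrho$, $\Pi$,
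$\varrho_1$ are the integrals of $vf$, $w^2f/v$, and $f$ with respect to
$dw\,dL$. Let $z:=\ln\bar E-\mu-\ln\gamma$, so that
$1-h/\bar E=1-e^{-z}v/\gamma$. Matter is present exactly where $z>0$. Near
the center $z=\kappa-\ln\gamma$, so the matter begins at $r=R_0$. Scaling
$w^2$ and $L-1$ by $e^{2z}-1$ we find that
\[
(\varrho,\varrho_1,\Pi)=\epsilon^{-n-1}z_+^n\,(g_1,g_2,z\,g_3),
\]
with functions $g_i(r,z)$ which are smooth and positive near $z=0$. An
integration by parts in $w$ shows that $\partial_z\Pi=\varrho+\Pi$. Hence
$(n+1)g_3=g_1$ at $z=0$, and clearly $g_2=g_1/\gamma$ there.

With $r=R_0+\epsilon\eta$ and $z=\epsilon\zeta$ the equations become
\[
\frac{d\zeta}{d\eta}=\frac1{r(1+r^2)}-\frac{m/r+\zeta_+^{n+1}g_3}{r-2m},\quad
\frac{dm}{d\eta}=\zeta_+^ng_1,\quad
\frac{dN}{d\eta}=\frac{\zeta_+^ng_2}{\sqrt{1-2m/r}},
\]
with zero data at $\eta=0$. The right hand side is $C^2$ in all variables
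and parameters, up to $\epsilon=0$. For $\epsilon=0$, and as long as
$\zeta>0$, the pressure $\Pi=\zeta^{n+1}g_3$ satisfies
\[
\frac{d\Pi}{dm}=\frac{d\zeta}{d\eta}
=\frac{\beta^2}{R_0}-\frac{m/R_0+\Pi}{R_0-2m}.
\]
In terms of $\alpha:=\sqrt{1-2m/R_0}$ the solution is
\[
\Pi=(1-\alpha)\left(\beta^2\alpha-\frac{1-\alpha}2\right),\qquad
N=R_0e^{-\kappa}(1-\alpha).
\]
So $\Pi$ has a simple zero at $\alpha=1-x$, where $m=M_0$ and $N=N_0$.
Since $dm/d\eta$ is a constant multiple of $\Pi^{n/(n+1)}$, this zero is
reached at a finite value of $\eta$, and $d\zeta/d\eta<0$ there. By
differentiable dependence on parameters and the implicit function theorem,
$\zeta$ returns to zero transversally for small $\epsilon$ as well. The
radius $\hat R$ where this happens, the values $M$ and $N$ there, and
$\bar E=\gamma(\hat R)\,(1-2M/\hat R)^{1/2}$ are $C^2$ functions of
$(\kappa,\epsilon)$ with the asserted limits.

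For $r>\hat R$ the Schwarzschild solution satisfies $z<0$ iff
$\bar E^2(\omega(r)-\omega(\hat R))<r-\hat R$. For small $\epsilon$ this
holds by \eqref{secant}, so there is no further matter. Finally,
$b(0)=\bar Ee^{-\kappa}\to B_0$, and $\mu$ varies by $O(\epsilon)$ across the
shell. On the support the inequality
$\frac12(e^{2\mu}q+\gamma_L^2/q)\leq\bar E$ then forces $L\to1$ and
$q\to q_0$.
\prfe

\end{document}
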